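\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{question}{Question}

\newcommand{\ZZ}{{\mathbf Z}}
\newcommand{\QQ}{{\mathbf Q}}
\newcommand{\PP}{{\mathbf P}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\Fbar}{{\overline{\FF}}}
\newcommand{\rhobar}{{\overline{\rho}}}
\newcommand{\taubar}{{\overline{\tau}}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\Ver}{\operatorname{Ver}}
\newcommand{\su}{{\mathsf u}}
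\newcommand{\sw}{{\mathsf w}}
\newcommand{\sx}{{\mathsf x}}

\begin{document}
\title{On the growth of the coefficient fields of level one Hilbert eigenforms with the weight}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $F$ be a real quadratic field ramified at a prime $p\equiv 1 \pmod 4$ with $p\ge 17$. We prove that the coefficient fields of level one Hilbert eigenforms over $F$ reach degree $\gg k$ for infinitely many parallel weights $k$, and degree $k^\delta$ for a positive proportion of all weights. This is an unconditional step towards the analogue of Maeda's conjecture over $F$. The large degree already occurs in a residue field above $p$. It comes from the $p$-power torsion of the elliptic curve $y^2=z^3-z$.
\end{abstract}

\section{Statement of the results}

Our main theorem shows that coefficient fields at level one can grow linearly with the weight. For a real quadratic field $F$, let $S_k(F)$ be the space of Hilbert cusp forms of parallel weight $k$ and level one. The central character may be any character of the narrow class group. For an eigenform $f\in S_k(F)$, let $E_f$ be the number field generated by its Hecke eigenvalues $a_\fq(f)$.

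\begin{thm}\label{main}
Let $p\ge 17$ be a prime with $p\equiv 1\pmod 4$, and let $F$ be a real quadratic field ramified at $p$. Let $D(k)$ be the largest residue degree of a prime above $p$ in any of the fields $E_f$ with $f\in S_k(F)$. There are constants $C,\delta>0$, depending only on $p$, with the following properties.
\begin{enumerate}[(a)]
\item For every $n\ge 3$ there is a weight $k$ with $p^{n+3}<k\le p^{n+4}$ and $D(k)\ge Ck$.
\item We have $D(k)\ge k^\delta$ for all $k\equiv \frac{p-9}{2}\pmod{2p}$ outside a set of density $0$.
\end{enumerate}
In particular, the same lower bounds hold for $\max_f\,[E_f:\QQ]$.
\end{thm}

The fields $F$ which admit such a prime $p$ have density $1$ when ordered by discriminant. The forms that we construct have the central character attached to $F(\sqrt p)/F$, which is trivial for $F=\QQ(\sqrt p)$. The image of their residual representation at the prime in question contains $\SL_2(\FF_p)$.

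Koo, Stein and Wiese \cite{KSW} proved that, for an elliptic newform without CM or inner twists, almost every eigenvalue generates the coefficient field. The corresponding argument over $F$ turns Theorem~\ref{main} into a statement on Hecke polynomials.

\begin{cor}\label{hecke}
Let $h^+$ be the narrow class number of $F$. For $k$ as in (a), respectively (b), and for a set of primes $\fq$ of density $1$, the characteristic polynomial of $T_\fq$ on $S_k(F)$ has an irreducible factor over $\QQ$ of degree at least $Ck/h^+$, respectively $k^\delta/h^+$.
\end{cor}

\begin{proof}
Let $f$ be the form constructed in the theorem. Its $p$-adic representation has Zariski dense image in $\GL_2$. Suppose that a conjugate $f^\sigma$ has $a_\fq(f^\sigma)=a_\fq(f)$ on a set of positive upper density. By \cite[Thm.~2]{Raj}, $f^\sigma$ is a twist of $f$. As both forms have level one, the twisting character is unramified at all finite places. There are thus at most $h^+$ such conjugates, and $[E_f:\QQ(a_\fq(f))]\le h^+$ for a set of $\fq$ of density $1$.
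\end{proof}

Here is an example. Take $F=\QQ(\sqrt{17})$ and $k=(9\cdot 17^{n+3}-3613)/2$ with $n\ge3$. The proof gives an eigenform $f\in S_k(F)$ and a prime of $E_f$ above $17$ of residue degree at least $2\cdot 17^{n-1}$. Modulo this prime, $f$ is a twist of the base change of $\Delta$.

\medskip

We now compare Theorem~\ref{main} with earlier work. Maeda's conjecture \cite{HM} predicts that the elliptic eigenforms of level one and weight $k$ form a single Galois orbit. It has been checked for $k\le 14000$ \cite{GM}, and an extension to Hilbert modular forms is discussed in \cite{DT}. The general lower bounds in the literature concern fixed weight and growing level $N$. Serre \cite{Ser} showed that the degrees are then unbounded, and his method leads to bounds of size $\log\log N$ (see \cite{SZ}). Congruences give $\log N$ for many prime levels \cite{BM}. Both bounds get worse as the weight increases. Hida \cite{Hid} studies families of fixed weight with growing $p$-power level. We know of no earlier lower bound by a positive power of the weight at a fixed level, over any totally real field.

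Buzzard asked whether the $p$-adic coefficient fields of elliptic eigenforms of fixed level have bounded degree (\cite[Question~4.4]{Buz}; see also \cite{KRW}). By Theorem~\ref{main}, over $F$ these degrees can grow linearly. We do not prove the analogue of Maeda's conjecture itself, since $S_k(F)$ has dimension of order $k^2$. The method also gives nothing over $\QQ$.

The proof uses a local invariant which does not exist over $\QQ_p$. At the ramified prime above $p$, the crystalline module of $f$ contains four lines: two Frobenius eigenlines and two Hodge lines. Their cross ratio is defined over an at most quadratic extension of a completion of $E_f$. For suitable weights we compute the residual representation from this cross ratio. The computation applies one rational map for each base $p$ digit of $k-1$, and the digit $(p-1)/2$ gives the Verschiebung of $y^2=z^3-z$. This yields components of the crystalline deformation space on which the cross ratio has constant reduction of large degree. We then show that they carry automorphic points.

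Several of the tools have precedents. Frobenius pull-backs of rank two bundles on the marked projective line were studied by Mochizuki and by Osserman \cite{Oss}. Isogenies of the elliptic double cover occur in a related setting in \cite{SYZ}. Our way of extracting an integral Frobenius matrix follows Kedlaya \cite{Ked} and Bergdall and Levin \cite{BL}. Global lifts are produced by the method of Khare and Wintenberger \cite{KW}.

\section{Geometric input}\label{geom}

From now on $p$ and $F$ are as in Theorem~\ref{main}. We put
$$c=\frac{p-1}{2},\qquad b=\frac{p-1}{4},\qquad m=p-11 .$$
Thus $c$ is even, $m\ge 6$, and $m/2$ is odd. In this section we work over $\Fbar_p$. Let $z$ be the coordinate on $\PP^1$ and let $\Sigma=\{0,1,-1,\infty\}$.

A \emph{configuration} is a family $\ell=(\ell_s)_{s\in\Sigma}$ of lines in a two-dimensional vector space $H$. Given coordinates on $H$, the \emph{slope} of a line is the ratio $v_1/v_2$ on it. We write $\ell(\xi)$ for the configuration with slopes $0,\ \xi+1,\ \xi-1,\ \infty$. A configuration with slopes $0,h_+,h_-,\infty$, where $h_+\neq h_-$ are finite, is isomorphic to $\ell(\xi)$ for
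\begin{equation}\label{cross}
\xi=\frac{h_++h_-}{h_+-h_-}.
\end{equation}

An \emph{exponent} is a triple $e=(e_0,e_1,e_\infty)$ of non-negative integers with $e_0,e_\infty$ even. Put $e_{-1}=e_1$ and $d=e_1+(e_0+e_\infty)/2$. The \emph{contact} at $s$ of a section of $H\otimes\OO(d)$ is its order of vanishing at $s$ modulo $\ell_s$. Let $\cL(\ell,e)$ be the sheaf of sections with contact at least $e_s$ at each $s\in\Sigma$. It is a rank two bundle of degree $0$. For $\ell=\ell(\xi)$, its space $W$ of global sections consists of the pairs of polynomials with
\begin{equation}\label{conds}
\deg v_1\le d,\quad \deg v_2\le d-e_\infty,\quad z^{e_0}\mid v_1,\quad (z\mp1)^{e_1}\mid v_1-(\xi\pm1)v_2 .
\end{equation}

We call $(\ell,e)$ \emph{balanced} if $\cL(\ell,e)$ is trivial. This holds if and only if two elements of $W$ have non-zero determinant, and also if and only if $\cL(\ell,e)(-1)$ has no non-zero section. In the balanced case, a \emph{basis matrix} is a matrix whose columns are a basis of $W$. The elements of $W$ with contact greater than $e_s$ at $s$ form a line $\ell'_s$, and we call $\ell'$ the \emph{derived configuration}. We say that $e$ \emph{sends $\xi$ to $\xi'$} if $(\ell(\xi),e)$ is balanced and $\ell'\cong\ell(\xi')$.

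\begin{lem}\label{compose}
Let $(\ell,e)$ be balanced, with basis matrix $Y$ and derived configuration $\ell'$. Let $q$ be a power of $p$ and let $e'$ be an exponent with entries less than $q$. Suppose that $(\ell',e')$ is balanced, with basis matrix $Y'$ and derived configuration $\ell''$. Then $(\ell,qe+e')$ is balanced, with basis matrix $Y(z^q)Y'(z)$ and derived configuration $\ell''$.
\end{lem}

\begin{proof}
Fix $s$ and choose coordinates in which $\ell_s$ and $\ell'_s$ have slope $0$. Let $t$ be $z-s$, or $1/z$ if $s=\infty$. Locally $Y=\diag(t^{e_s},1)G(t)$, where $G$ is invertible and $G_{12}(0)=0$. Replacing $z$ by $z^q$ replaces $t$ by $t^q$. Hence the first coordinate of $Y(z^q)v$ is $t^{qe_s}(G_{11}(0)v_1+O(t^q))$. For $i\le q$, it follows that $Y(z^q)v$ has contact at least $qe_s+i$ if and only if $v$ has contact at least $i$. Apply this with $i=e'_s$ and $i=e'_s+1$.
\end{proof}

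Let $\cE/\FF_p$ be the elliptic curve $y^2=z^3-z$. It is ordinary because $p\equiv1\pmod 4$, so its Verschiebung $\Ver$ is \'etale. Define $\Lambda,\Xi\in\FF_p(\xi)$ by
$$\Lambda\Big(\frac1{z(P)}\Big)=\frac{1}{z(\Ver P)},\qquad
\Xi(\xi)=\frac{\xi(\xi^2+3)(9\xi^2+7)}{(3\xi^2+1)(7\xi^2+9)} .$$

\begin{lem}\label{steps}
\begin{enumerate}[(a)]
\item For even $a\ge0$, the exponent $(0,a,0)$ sends $\xi$ to $\xi$.
\item For $1\le a\le c$, there is $\kappa_a\in\FF_p^\times$ such that $(0,a,2a)$ sends $\xi$ to $\kappa_a\xi$. So does $(2a,a,0)$, provided that $\xi,\kappa_a\xi\ne\pm1$.
\item The exponent $(c,2,c)$ sends $\xi$ to $\Xi(\xi)$, provided that
$$(\xi^2+3)(3\xi^2+1)(7\xi^2+9)(9\xi^4+14\xi^2+9)\neq0 .$$
This condition holds for $\xi=0$ and for $\xi^2=-7/9$.
\item The exponent $(c,c,c)$ sends $\xi$ to $\Lambda(\xi)$ if $\xi=1/z(P)$ with $\Ver P\notin\cE[2]$. It also sends $0$ to $0=\Lambda(0)$.
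\end{enumerate}
\end{lem}

\begin{proof}
(a) The sections $(1\pm z)^a(\xi\pm1,1)$ form a basis of $W$ and span $\ell'_{\pm1}$. Since $a$ is even, they take the values $(\xi\pm1,1)$ both at $0$ and at $\infty$.

(b) Let $Q=\gamma\int_0^z(1-t^2)^{a-1}dt$, where $\gamma=\frac{3\cdot5\cdots(2a-1)}{2\cdot4\cdots(2a-2)}\in\FF_p^\times$. Then $Q(\pm1)=\pm1$, and
\begin{equation}\label{wall}
\begin{pmatrix}(1-z^2)^a& Q+\xi-\xi(1-z^2)^a\\0&1\end{pmatrix}
\end{equation}
is a basis matrix for $(0,a,2a)$. Its columns span $\ell'_\infty$ and $\ell'_0$. Differentiating the first row shows that $\ell'_{\pm1}$ has slope $\xi\pm\gamma/(2a)$. Thus $\kappa_a=2a/\gamma$. The second claim follows by applying $z\mapsto1/z$, because exchanging $\ell_0$ and $\ell_\infty$ turns $\ell(\xi)$ into $\ell(-\xi)$ when $\xi\ne\pm1$.

(c) We solve \eqref{conds}, using that $c$ is even and equals $-1/2$ in $\FF_p$. The solutions are the pairs $(z^cP_1,P_2)$, depending on two parameters $A$ and $B$, with
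\begin{align*}
P_1&=((\xi^2+3)A+2\xi B)z^2+(8\xi A+4B)z+(3\xi^2+1)A+2\xi B,\\
P_2&=Bz^2+4Az+4\xi A+3B .
\end{align*}
The map $(A,B)\mapsto(P_1(0),P_2(0))$ has determinant $\xi^2+3$, so the pair is balanced. Applying $(z\frac{d}{dz})^2$ at $z=\pm1$ shows that $\ell'_{\pm1}$ has the equation
$$(3\xi^2\mp2\xi+3)A+(\xi\mp3)B=0.$$
In the coordinates $(P_1(0),B)$, the lines $\ell'_0$ and $\ell'_\infty$ have slopes $0$ and $\infty$, and $\ell'_{\pm1}$ has slope
$$(\xi\pm1)\,\frac{3\xi^2\pm2\xi+3}{3\xi^2\mp2\xi+3}.$$
Now \eqref{cross} gives $\Xi(\xi)$. At $\xi^2=-7/9$ the four factors in the condition are $20/9$, $-4/3$, $32/9$ and $32/9$.

(d) For $P\notin\cE[2]$, put $\cN_P=\OO_\cE(P+O)$ and $H=H^0(\cN_P)$. The bundle $z_*\cN_P$ has degree $0$, and $H^0(\cN_P(-2O))=0$. Therefore $z_*\cN_P=H\otimes\OO$. Let $\ell_s\subset H$ consist of the sections vanishing at the point $\tilde s\in\cE[2]$ above $s$. The space $H$ has the basis $1,\ (y+y(P))/(z-z(P))$. Evaluating it on $\cE[2]$ and using \eqref{cross}, we get $\ell\cong\ell(1/z(P))$.

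Let $\Fr$ be the Frobenius endomorphism of $\cE$. Pulling back sections gives a map $H\otimes\OO\to z_*\Fr^*\cN_P$, which is an isomorphism outside $\Sigma$. Choose a basis $n_1,n_2$ of $H$ with $n_2\in\ell_s$. These sections have orders $0$ and $1$ at $\tilde s$. Hence $v_1\Fr^*n_1+v_2\Fr^*n_2$ has order
$$\min(2\operatorname{ord}_s v_1,\ 2\operatorname{ord}_s v_2+p)$$
at $\tilde s$. This is at least $p-1$ exactly when $v$ is regular with contact at least $c$. It is at least $p$ exactly when, moreover, the contact exceeds $c$. As $d=p-1$, the bundle $\cL(\ell,e)$ is the direct image of
$$\Fr^*\cN_P\big(2(p-1)O-(p-1)\cE[2]\big)\cong\cN_{\Ver P},$$
and $\ell'_s$ consists of the sections of $\cN_{\Ver P}$ vanishing at $\tilde s$. This proves the first claim.

Now let $\xi=0$. The involution $\iota(v)=(-v_1(-z),v_2(-z))$ preserves the contact conditions. Let $v\ne0$ be an eigenvector of $\iota$ among the sections of $\cL(\ell,e)(-i)$, with $i=0$ or $1$. Neither $v_1$ nor $v_2$ is zero, since otherwise the other would have $3c>d$ zeros. So $v_1/v_2$ is an odd, non-constant function of degree less than $p$. The Wronskian $v_1'v_2-v_1v_2'$ is therefore a non-zero section of $\OO(4c-2i-2)$. At each $s$ its order is at least the contact minus one. It is an even polynomial, so its order at $0$ is at least $c$.

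The Wronskian thus has at least $4c-3$ zeros. This excludes $i=1$, so the pair is balanced. If $\ell'_1=\ell'_{-1}$, this line contains an eigenvector whose Wronskian has at least $4c-1$ zeros, which is again impossible. Finally, $\ell'_0$ and $\ell'_\infty$ are cut out by the coefficients of $z^c$ in $v_1$ and in $v_2$. On these two linear forms $\iota$ acts by $-1$ and by $1$, so they are coordinates on $W$. As $\iota$ exchanges $\ell'_1$ and $\ell'_{-1}$, these lines have opposite slopes. Hence $\ell'\cong\ell(0)$.
\end{proof}

We write base $p$ expansions as words, starting with the most significant digit. A power of a letter denotes repetition. Put
$$\sw=b\,c\,b^{\,p-2},\qquad \su_n=b\,c^{\,n}\,2\,b .$$
Both words have even digit sum. We call an integer $r$ \emph{$j$-admissible} if its expansion is
\begin{equation}\label{word}
\sx_0\,\sw\,\sx_1\,\sw\,\cdots\,\sw\,\sx_{j-n}\;\su_n\;\sx_{j-n+1}\;\tfrac m2 ,
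\end{equation}
where $3\le n\le j$ and the $\sx_i$ are words, possibly empty, with even digit sum. Such an $r$ is odd.

To $r$ we attach an exponent $e=(e_0,r,e_\infty)$ by assigning exponents to the pieces of \eqref{word}:
\begin{itemize}
\item each $\sx_i$, read as an even integer, gets $(0,\sx_i,0)$;
\item inside $\sw$ and $\su_n$, a letter $c$ gets $(c,c,c)$, the letter $2$ gets $(c,2,c)$, and the letters $b$ get $(0,b,c)$ and $(c,b,0)$ alternately, in this order;
\item the last digit gets $(0,m/2,m)$.
\end{itemize}
We add these triples, each multiplied by the power of $p$ of its position. The last digits of $e_0$ and $e_\infty$ are $0$ and $m$. Every other digit of $e_\infty$ equals the next lower digit of $e_0$. Hence
\begin{equation}\label{shift}
e_\infty=pe_0+m .
\end{equation}

\begin{prop}\label{charp}
Let $r$ be $j$-admissible, with exponent $e$. There is $\xi_0\in\Fbar_p$ of degree at least $C_0p^j$ over $\FF_p$, where $C_0>0$ depends only on $p$, such that the following holds for all $\xi$ in a Zariski open set containing $0$ and $\xi_0$.
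\begin{enumerate}[(a)]
\item The pair $(\ell(\xi),e)$ is balanced, and $\ell'_0\ne\ell'_\infty$.
\item Let $v$ span $\ell'_0$ and write $v_1=y_dz^d+y_{d-1}z^{d-1}+\cdots$. Then $y_{d-1}\ne0$. As a function of $\xi$, the ratio $y_d/y_{d-1}$ vanishes at $0$ and has a simple zero at $\xi_0$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\kappa=\kappa_b$ and write $e=pe^*+(0,m/2,m)$. Since $\kappa^{p-2}=\kappa^{-1}$, Lemmas~\ref{compose} and~\ref{steps} show that each word $\sw$ sends $\xi$ to $\kappa^{-1}\Lambda(\kappa\xi)$. Hence $e^*$ sends $\xi$ to
$$\Theta(\xi)=\kappa\,\Xi(\Lambda^{\circ j}(\kappa\xi)),$$
as long as the provisos of Lemma~\ref{steps} hold at every step. They hold for all but finitely many $\xi$. They hold for $\xi=0$, and $\Theta(0)=0$.

Choose $P_*\in\cE(\Fbar_p)$ with $z(P_*)^2=-9/7$. It is not in $\cE[2]$. The kernel of $\Ver^j$ is cyclic of order $p^j$. So we can choose $P$ with $\Ver^jP=P_*$ whose $p$-primary component has order at least $p^j$. Put $\xi_0=1/(\kappa z(P))$.

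None of the points $\Ver^iP$ with $i\le j$ lies in $\cE[2]$. For $i\le j-3$, the order of $\Ver^iP$ is at least $p^3>\#\cE(\FF_{p^2})$, so $z(\Ver^iP)\notin\FF_p$. Thus the steps $(c,b,0)$ are only applied to $0$ or to elements outside $\FF_p$, and all provisos hold at $\xi_0$. The map $\Lambda^{\circ j}$ is \'etale at $\kappa\xi_0$, and $1/z(P_*)$ is a simple zero of $\Xi$. Hence $\xi_0$ is a simple zero of $\Theta$.

Frobenius acts on $\cE[p^\infty](\Fbar_p)$ by the unit root $\zeta\in\ZZ_p^\times$, which has infinite order. If $\xi_0$ has degree $g$, then $\zeta^g\equiv\pm1\pmod{p^j}$. This gives $g\ge C_0p^j$.

Part (a) now follows from Lemmas~\ref{compose} and~\ref{steps}(b). For (b), let $Y^*$ be a basis matrix for $e^*$ in which the derived configuration is $\ell(\Theta)$, and write $d=pd^*+m$. By \eqref{wall} we may take
$$v_1=Y^*_{11}(z^p)\big(Q+\Theta-\Theta\,(1-z^2)^{m/2}\big)+Y^*_{12}(z^p),\qquad \deg Q=m-1 .$$
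We have $\deg\det Y^*=2d^*-e^*_\infty$ and $\deg Y^*_{21}<d^*-e^*_\infty$, so $\deg Y^*_{11}=d^*$. Therefore $y_{d-1}\neq0$, and $y_d/y_{d-1}$ is a non-zero constant times $\Theta$.
\end{proof}

\section{Galois theoretic input}\label{galois}

Let $\varepsilon$ be the $p$-adic cyclotomic character and $\omega$ its reduction. Hecke eigenvalues are traces of geometric Frobenius elements, so a form of weight $k$ has determinant $\varepsilon^{1-k}$ up to finite order. A local de Rham representation has \emph{weight $k$} if its Hodge filtration jumps at $0$ and $k-1$ for every embedding. From now on $\OO$ is the ring of integers of a sufficiently large finite extension of $\QQ_p$, with residue field $\FF$. A \emph{point} of an $\OO$-algebra is a continuous homomorphism to the integers of a finite extension of $\OO[1/p]$.

For two potentially crystalline lifts of one residual representation, $\tau_1\sim\tau_2$ means that they lie on the same geometric component of a potentially crystalline lifting ring. This is an equivalence relation and is preserved by restriction to open subgroups. It holds between two lattices in the same representation if both have trivial reduction \cite[\S1.4]{BLGGT}.

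\begin{lem}\label{residual}
There is an elliptic cuspidal eigenform of level one and weight $p-5$ whose mod $p$ representation $\rhobar_0$ has the following properties. Its image contains $\SL_2(\FF_p)$. Its restriction to $G_{\QQ_p}$ is a non-split extension of an unramified twist of $\omega^{6-p}$ by an unramified character.
\end{lem}

\begin{proof}
We first find an eigenform with $a_2\not\equiv1+2^{p-6}$. Put $U_i(t)=(\alpha^i-\beta^i)/(\alpha-\beta)$, where $\alpha,\beta$ are the roots of $X^2-tX+2$. By the Eichler--Selberg formula, the trace of $T_2$ on the cusp forms of weight $p-5$ is
$$t_2=-1-\tfrac12U_{p-6}(0)-U_{p-6}(1)-\tfrac12U_{p-6}(2).$$
Modulo $p$, the number $U_{p-6}(t)$ is $-U_5(t)/32$ if $t^2-8$ is a square, and $-U_7(t)/64$ otherwise. The first case applies to $t=2$. We have $U_5(t)=4,-1,-4$ for $t=0,1,2$, and $U_7(t)=-8,7$ for $t=0,1$. So $128\,t_2$ is congruent to one of $-132,-148,-114,-130$.

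Suppose that all eigenvalues were congruent to $1+2^{p-6}\equiv33/32$. The dimension is $(p-13)/12$ or $(p-5)/12$, according as $p\equiv1$ or $5\pmod{12}$. Then $128\,t_2\equiv-143$ or $-55$. In the first case $p$ divides $5\cdot11\cdot13\cdot29$, and in the second it divides $59\cdot75\cdot77\cdot93$. No prime $p\ge17$ in the respective class does so.

Take an eigenform with $a_2\not\equiv1+2^{p-6}$. If it were not ordinary, a twist of $\rhobar_0$ would come from a level one cusp form of weight $8$ \cite{Edi}. So it is ordinary. If $\rhobar_0$ were reducible, its characters would be powers of $\omega$, hence $1$ and $\omega^{6-p}$, contrary to the choice of $a_2$. If it were split at $p$, there would be a cuspidal companion form of level one and weight $6$ \cite{Gro,Edi}. Thus $\rhobar_0$ is irreducible and wildly ramified. By Dickson's theorem its image contains $\SL_2(\FF_p)$ in a suitable basis.
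\end{proof}

Fix a $j$-admissible $r$, and let $e$, $d$, $\xi_0$ be as in Section~\ref{geom}. By \eqref{shift}, the integer
$$h=d-e_0-m=r+ce_0-m/2$$
is even. Let $\eta$ be the quadratic character of $\QQ(\sqrt p)$, and put
$$\rhobar=\rhobar_0\otimes\omega^{-h/2},\qquad\psi=\varepsilon^{-r}\eta .$$
Since $h+p-6\equiv r+c\pmod{p-1}$, the character $\psi$ lifts $\det\rhobar$.

Let $L$ be the completion of $F$ above $p$, and choose a uniformizer $\pi$ with $\pi^2\in\QQ_p$. We normalize valuations by $\operatorname{val}(\pi)=1$. We assume that $\xi_0\in\FF$ and that $\OO$ contains a square root $\varpi$ of $\pi$. The representation $\taubar=\rhobar|_{G_L}$ is a non-split extension of a character $\chi_2$ by a character $\chi_1$. On inertia, $\chi_2/\chi_1=\omega^5$ and $\omega$ has order $c\ge8$. Hence $\chi_1\ne\chi_2$, and no ratio $\chi_i/\chi_{i'}$ equals $\omega$.

Let $G_\infty$ be the absolute Galois group of $L(\pi^{1/p^\infty})$. We use Fontaine's covariant equivalence between representations of $G_\infty$ and \'etale $\varphi$-modules. The latter are given by matrices of Laurent series in $u$, where $\varphi(u)=u^p$ and $\varphi$ fixes the coefficients. For instance, $\omega^{-1}$ corresponds to a constant multiple of $u^2$. Since $G_\infty$ surjects onto the tame quotient of $G_L$, a semisimple mod $p$ representation of $G_L$ is determined by its restriction.

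\begin{lem}\label{restrict}
\begin{enumerate}[(a)]
\item Consider $\OO[G_L]$-modules of finite length with composition factors among $\chi_1,\chi_2$. All their $G_\infty$-submodules are $G_L$-stable, and all $G_\infty$-homomorphisms between them are $G_L$-equivariant.
\item Let $\bar t$ be $\taubar$ or $\chi_1\oplus\chi_2$. Let $t$ be a lift of $\bar t|_{G_\infty}$ to a profinite local $\OO$-algebra $S$. Suppose that, at each member of a set of points separating the elements of $S$, it is a lattice in the restriction of a representation of $G_L$. Then $t$ extends to a lift of $\bar t$ to $S$ which specializes to these representations.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The map $H^1(G_L,\chi)\to H^1(G_\infty,\chi)$ is injective for $\chi\neq\omega$ \cite[Lemma~5.4.2]{GLS}. By induction on the length of $M$, we get $\operatorname{Hom}_{G_L}(\chi_i,M)=\operatorname{Hom}_{G_\infty}(\chi_i,M)$. So simple $G_\infty$-submodules are $G_L$-stable, and by a second induction all $G_\infty$-submodules are. For homomorphisms, apply this to their graphs.

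(b) By (a), each of the lattices is $G_L$-stable and lifts $\bar t$. This gives a map from the universal lifting ring $R^\square$ of $\bar t$ to the product of the rings of values of the points. The compact ring $S$ is a closed subring of this product. By (a), a lift of $\bar t$ to the dual numbers is determined by its restriction to $G_\infty$. Therefore $R^\square$ is topologically generated over $\OO$ by the matrix entries of elements of $G_\infty$, and its image lies in $S$.
\end{proof}

We now lift Proposition~\ref{charp} to characteristic $0$. The linear conditions \eqref{conds} are defined over $\ZZ_p[\xi]$, and modulo $p$ they are independent at $0$ and at $\xi_0$. Invert a suitable polynomial whose reduction vanishes at neither point, and complete $p$-adically. Over the resulting ring $R_0$ there is a basis matrix $Y$ with
$$Y_{11}\equiv z^{e_0},\quad Y_{12}\equiv0\pmod{z^{e_0+1}},\qquad \deg Y_{21}<d-e_\infty,\qquad Y_{22}(0)=1 .$$
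Then $\det Y=z^{e_0}(1-z^2)^r$. For $\widetilde Y=(1-z^2)^{-r}Y$ we can write
\begin{equation}\label{birkhoff}
\widetilde Y=\diag(z^{e_0},1)\,B(z),\qquad \widetilde Y^{-1}=A(1/z)\,\diag(z^{d-e_\infty-e_0},z^{d-e_0}).
\end{equation}
Here $B\in\GL_2(R_0[[z]])$, the matrix $B(0)$ is lower triangular unipotent, and
$$A(t)=\begin{pmatrix}t^{d-e_\infty}Y_{22}(1/t)&-t^dY_{12}(1/t)\\-t^{d-e_\infty}Y_{21}(1/t)&t^dY_{11}(1/t)\end{pmatrix}\in M_2(R_0[t]).$$
We have $A_{21}(0)=0$ and $\det A=(t^2-1)^r$. By Proposition~\ref{charp}(b) we may assume that $A_{12}'(0)$ is a unit. The reduction of
$$J=A_{12}(0)/A'_{12}(0)\in R_0$$
vanishes at $0$ and has a simple zero at $\xi_0$.

Let $R$ be a $p$-adically complete, $p$-torsion free algebra over $R_0\otimes\OO$, and let $\mu_1,\mu_2\in R^\times$. Put
$$\beta_i=\mu_i/A_{ii}(0),\qquad\alpha_1=\beta_1\pi^{d-e_\infty},\qquad\alpha_2=\beta_2\pi^{d-e_0}.$$
At each point of $R$ we obtain a filtered $\varphi$-module $\mathbf D$ over $L$ of weight $r+1$. Its Frobenius is $\diag(\alpha_1,\alpha_2)$, and its Hodge line at the embedding $\pi\mapsto\pm\pi$ has slope $\xi\pm1$.

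\begin{prop}\label{normal}
At every point of $R$ we have $\mathbf D=D_{\rm cris}(V)$ for a crystalline representation $V$. There is a matrix $\Psi$ of Laurent series over $R$ which at every point defines the $\varphi$-module of a $G_\infty$-stable lattice in $V$. Modulo each power of $p$ it is a Laurent polynomial. It can be chosen to satisfy either of the following congruences modulo $\varpi$:
\begin{enumerate}[(i)]
\item $\Psi\equiv u^h\diag(\mu_1,\mu_2u^m)$;
\item $\Psi\equiv u^h\begin{pmatrix}\mu_1&u^{m-1}+xu^m\\0&\mu_2u^m\end{pmatrix}$, provided that $J=\pi x$ with $x\in R$.
\end{enumerate}
\end{prop}

\begin{proof}
Kisin \cite[\S1.2]{Kis06} attaches to $\mathbf D$ a vector bundle $\cM$ on the open unit disc. Its sections are meromorphic $\mathbf D$-valued functions, and $\varphi(v)(u)=\diag(\alpha_1,\alpha_2)v(u^p)$. The map $\varphi^*\cM\to\cM$ is an isomorphism away from $u=\pm\pi$. Put $z=u/\pi$. On $\operatorname{val}(u)>1/p$, the sections of $\cM$ are the functions $(1-z^2)^{-r}v$, where $v$ is holomorphic and has contact at least $r$ with the Hodge lines at $z=\pm1$.

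We use the following criterion (\cite[1.3.8, 1.3.13, 2.1.5]{Kis06} and \cite[Thm.~6.3.3]{Ked}). Suppose that near the boundary of the disc $\cM$ has a basis in which the matrix $\Psi$ of $\varphi$ has integral coefficients, and that $\det\Psi$ has non-zero reduction. Then $\mathbf D=D_{\rm cris}(V)$, and $\Psi$ defines a $G_\infty$-stable lattice in $V$.

The columns of $\widetilde Y(u/\pi)$ are a basis of $\cM$ on $1/p<\operatorname{val}(u)<\infty$. By \eqref{shift} and \eqref{birkhoff}, the matrix of $\varphi$ on the circle $\operatorname{val}(u)=1/2$ is
$$\widetilde Y(u/\pi)^{-1}\diag(\alpha_1,\alpha_2)\widetilde Y(u^p/\pi)=u^h\,A(\pi/u)\,\diag(\beta_1,\beta_2u^m)\,B(u^p/\pi).$$
Write it as $u^h(1+X)M$, with $M=A(\pi/u)\diag(\beta_1,\beta_2u^m)$. Put $U=u/\varpi$ and $\cB=R\langle U,U^{-1}\rangle$. Then
$$\pi/u=\varpi U^{-1},\qquad u^p/\pi=\varpi^{p-2}U^p,\qquad\varphi(U)=\varpi^{p-1}U^p .$$
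Conjugate $B(u^p/\pi)-1$ by $\diag(\beta_1,\beta_2u^m)$. The diagonal entries of the result are divisible by $\varpi^{p-2}$, the upper right entry by $\varpi^{p-2-m}=\varpi^9$, and the lower left entry by $\varpi^m$. Since $A(\pi/u)\in\GL_2(\cB)$, we get $X\in\varpi^6M_2(\cB)$.

Multiply the first basis vector by $\theta$, where $\theta=\varpi^{-1}$ in case (i) and $\theta=\pi A'_{12}(0)\beta_2$ in case (ii). This divides the upper right entries of $M$ and $X$ by $\theta$ and multiplies their lower left entries by $\theta$. The new $M$ is a Laurent polynomial in $u$ over $R$, and $u^hM$ satisfies the required congruence. Moreover,
$$M\in M_2(\cB),\qquad \varpi^mM^{-1}\in M_2(\cB),\qquad X\in\varpi^4M_2(\cB).$$

It remains to remove the positive powers of $U$ from $X$. Suppose that $X=X^-+X^+$ with $X^-\in\varpi M_2(R\langle U^{-1}\rangle)$ and $X^+\in\varpi^iM_2(UR\langle U\rangle)$, where $i\ge1$. For $g=1+X^+$ we have
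$$g^{-1}(1+X)M\varphi(g)=(1+g^{-1}X^-)(1+M\varphi(X^+)M^{-1})M=(1+X')M .$$
Here $X'\equiv X^-\pmod{\varpi^{i+1}}$, because $p-1>m$. Iterating, we find $G\in\GL_2(R\langle U\rangle)$ such that in the basis $\widetilde YG$ the matrix of $\varphi$ is
$$\Psi=u^h(1+X_\infty)M,\qquad X_\infty\in\varpi M_2(R\langle\varpi/u\rangle).$$
This matrix has the asserted shape. At each point of $R$, it converges and is invertible on $0<\operatorname{val}(u)\le1/2$. The basis $\widetilde YG$ is defined on $1/2\le\operatorname{val}(u)\le p/2$. The relation $\widetilde YG=\varphi(\widetilde YG)\Psi^{-1}$ extends it successively to $0<\operatorname{val}(u)\le p/2$. So the criterion applies.
\end{proof}

\begin{prop}\label{component}
There is a lift $T$ of $\rhobar|_{G_{\QQ_p}}$ of weight $r+1$ and determinant $\psi$ which is crystalline over $L$. There is also a quotient $S\cong\OO[[x,x']]$ of the universal deformation ring of $\taubar$, all of whose points $\tau$ have the following properties.
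\begin{enumerate}[(a)]
\item The representation $\tau$ is crystalline of weight $r+1$ and has determinant $\psi$.
\item If $\tau[1/p]$ has a model over a finite extension $K$ of $\QQ_p$, then the residue field of $KL$ contains $\xi_0$.
\item If $L'/L$ is finite and $\taubar|_{G_{L'}}$ is trivial, then $\tau|_{G_{L'}}\sim T|_{G_{L'}}$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: the $\varphi$-module of $\taubar$.} The representation $\taubar$ extends to $G_{\QQ_p}$, and $\pi^2$ is a uniformizer of $\QQ_p$. So its $\varphi$-module is defined over $\FF((u^2))$. By Lemma~\ref{residual} it has an upper triangular matrix over this field, with diagonal entries $\lambda_1u^h$ and $\lambda_2u^{h+2p-12}$ for some $\lambda_i\in\FF^\times$. Dividing the second basis vector by $u$ gives
$$u^h\begin{pmatrix}\lambda_1&w\\0&\lambda_2u^m\end{pmatrix},$$
where $w$ is an odd Laurent series. The extension class is the image of $w$ in
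$$\mathcal H=\FF((u))/\{\lambda_1\varphi(g)-\lambda_2u^mg\,:\,g\in\FF((u))\}.$$
The relations preserve parity, so $\mathcal H$ is the sum of an even and an odd part. If $g$ has order at most $0$, so does $\lambda_1\varphi(g)-\lambda_2u^mg$. Otherwise this series has order greater than $m$. Hence $u^{m-1}$ and $u^m$ are linearly independent in $\mathcal H$.

We have $\alpha_1\alpha_2=(-\pi^2)^r\mu_1\mu_2$. Thus the condition $\det V=\psi$ says that $\mu_1\mu_2$ is a certain unit $\nu\in\ZZ_p^\times$. Taking determinants in Proposition~\ref{normal} shows that $\nu$ lifts $\lambda_1\lambda_2$. Fix lifts $\tilde\lambda_i\in\OO$ of $\lambda_i$ with product $\nu$.

For any $x\in\OO$, Hensel's lemma gives a solution $\xi$ of $J=\pi x$ lifting $\xi_0$. Apply Proposition~\ref{normal}(ii) to it with $\mu_i=\tilde\lambda_i$. By Lemma~\ref{restrict}(a) the resulting lattice is $G_L$-stable. So the image of $H^1(G_L,\chi_1/\chi_2)$ in $\mathcal H$ contains $u^{m-1}$ and $u^m$. This cohomology group has dimension $2$, so they span the image. The class of $w$ is non-zero and odd. After scaling the basis, we may therefore take $w=u^{m-1}$.

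\emph{Step 2: the ring $S$.} Let $S=\OO[[x,x']]$, and let $\xi\in S$ be the solution of $J=\pi x$ lifting $\xi_0$. Put $\mu_1=\tilde\lambda_1(1+x')$ and $\mu_2=\nu/\mu_1$. Proposition~\ref{normal}(ii), Step 1 and Lemma~\ref{restrict}(b) give a deformation of $\taubar$ to $S$ which satisfies (a).

Suppose that a tangent vector $(\dot x,\dot x')$ gives the trivial deformation. As $\chi_1\ne\chi_2$, a trivialization respects the rank one submodules, which forces $\dot x'=0$. The extension class can then only change by a scalar, so $\dot x=0$ by Step 1. Hence the universal deformation ring surjects onto $S$.

The eigenvalues $\alpha_1,\alpha_2$ have different valuations. If $\tau[1/p]$ has a model over $K$, both Frobenius eigenlines and both Hodge lines are therefore defined over $KL$. By \eqref{cross}, the value of $\xi$ lies in $KL$. This value reduces to $\xi_0$, which proves (b).

\emph{Step 3: the lift $T$.} Take $\xi=0$ and $\mu_i=\tilde\lambda_i$. Then $J\in p\ZZ_p$, so $x=J/\pi$ reduces to $0$. Proposition~\ref{normal}(ii) gives a $G_L$-stable lattice $T\subset V$ with reduction $\taubar$. The matrix $\diag(-1,1)$ commutes with the Frobenius of $\mathbf D$ and exchanges the two Hodge lines. It is thus a descent datum for $L/\QQ_p$, and $V$ extends to $G_{\QQ_p}$.

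A lattice with the non-split reduction $\taubar$ is unique up to homothety, and $\taubar$ is invariant under conjugation by $G_{\QQ_p}$. Hence $T$ is $G_{\QQ_p}$-stable. Since $\taubar$ has only scalar endomorphisms, two extensions of it to $G_{\QQ_p}$ differ at most by the character of $L/\QQ_p$. After twisting if necessary, $T$ lifts $\rhobar|_{G_{\QQ_p}}$. Its determinant agrees with $\psi$ both residually and on $G_L$, so it equals $\psi$.

\emph{Step 4: proof of (c).} Apply Proposition~\ref{normal}(i) to $R=R_0\otimes\OO$ with $\mu_i=\tilde\lambda_i$. The coefficients of $\Psi$ lie in $\OO+\varpi R$, and only finitely many are non-zero modulo a given power of $p$. So the closed $\OO$-subalgebra of $R$ which they generate is local and profinite. By Lemma~\ref{restrict}(b), we obtain a map to $R$ from the crystalline lifting ring of $\chi_1\oplus\chi_2$. The ring $R$ is a domain, and it remains one when $\OO$ is enlarged. Hence all members of this family are related by $\sim$.

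The family contains a lattice in $T[1/p]$, and a lattice in the representation at the point $x=x'=0$ of $S$. Over $L'$ all the reductions involved are trivial, so the choice of lattice does not matter. Finally, all points of $S$ are related to one another by $\sim$.
\end{proof}

\section{Proof}

To find a Hilbert eigenform among the points of $S$ we need two known results. The first is a consequence of Kisin's proof of the Breuil--M\'ezard conjecture for $\QQ_p$. We state it for the representation $\rhobar$ and the character $\psi$ of Section~\ref{galois}.

\begin{thm}[Kisin]\label{kisin}
Let $T$ be a potentially crystalline lift of $\rhobar|_{G_{\QQ_p}}$ of weight $r+1$ and determinant $\psi$. There is a solvable totally real Galois extension $F_1/\QQ$, in which $p$ splits completely, and a modular lift $\rho_1$ of $\rhobar|_{G_{F_1}}$ with the following properties. It is unramified outside $p$, it has determinant $\psi$, and $\rho_1|_{G_{F_{1,w}}}\sim T$ for all $w\mid p$.
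\end{thm}

\begin{proof}
The representation $\rhobar$ is modular and unramified outside $p$, and its image contains $\SL_2(\FF_p)$. Its restriction to $G_{\QQ_p}$ is not a twist of an extension of $1$ by $\omega$. After a solvable base change split at $p$, the patched module of minimal level is therefore faithful, by \cite[Cor.~2.2.17]{Kis09} (see also \cite[App.~B]{GK}). The proof of \cite[Prop.~3.7]{Cal} deduces from this that every local component contains a modular point.
\end{proof}

\begin{thm}[Thorne]\label{thorne}
Let $F'$ be a CM field with $\zeta_p\notin F'$, whose primes above $p$ are split over its maximal totally real subfield. Let $\rho_1$ be the $p$-adic representation of a regular algebraic, cuspidal, polarized automorphic representation of $\GL_2$ over $F'$ which is unramified at all finite places. Assume that the image of $\rhobar_1$ contains $\SL_2(\FF_p)$.

Consider the polarized deformations of $\rhobar_1$, with the same multiplier as $\rho_1$, which are unramified outside $p$ and lie on the crystalline component of $\rho_1$ at every prime above $p$. Their universal ring is finite over $\OO$, and all its points are automorphic.
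\end{thm}

\begin{proof}
These are \cite[Thms.~7.1 and 10.1]{Tho}, in the form of \cite[Thms.~2.3.1 and 2.3.2]{BLGGT}. The residual image over $F'(\zeta_p)$ is adequate because it is irreducible and $p\ge7$.
\end{proof}

\begin{thm}\label{depth}
Let $r$ be $j$-admissible. There is an eigenform $f\in S_{r+1}(F)$ and a prime of $E_f$ above $p$ of residue degree at least $\frac12C_0p^j$. The representation of $f$ at this prime lifts $\rhobar|_{G_F}$ and has determinant $\psi$.
\end{thm}

\begin{proof}
Let $T$ and $S$ be as in Proposition~\ref{component}. Let $R_F$ be the universal ring for the deformations of $\rhobar|_{G_F}$ which have determinant $\psi$, are unramified outside $p$, and are given at the prime above $p$ by a map from $S$. The representation is totally odd and is absolutely irreducible over $F(\zeta_p)$. The usual presentation of global deformation rings over local ones \cite[\S3.23]{Gee} gives
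$$\dim R_F\ge\dim S-[F:\QQ]=1 .$$

Let $F_1$ and $\rho_1$ be given by Theorem~\ref{kisin}. Choose a CM field $F'\supset FF_1$, solvable and Galois over $F$, which satisfies the conditions of Theorem~\ref{thorne} and is such that $\rhobar$ is trivial on its decomposition groups above $p$. Such a field exists by \cite[\S A.2]{BLGGT}. As $\SL_2(\FF_p)$ is perfect, it is still contained in $\rhobar(G_{F'})$. Since $T$ is crystalline over $L$, the base change of $\rho_1$ to $F'$ comes from an automorphic representation which is unramified at all finite places. It is polarized with multiplier $\psi$.

By Proposition~\ref{component}(c), and because $S$ is reduced and flat, the universal deformation over $R_F$ restricts to a deformation of the kind considered in Theorem~\ref{thorne}. The induced map of deformation rings is finite (see \cite[\S3.25]{Gee} and \cite[Lemma~1.2.3]{BLGGT}). So $R_F$ is finite over $\OO$. Having dimension at least $1$, it has a point $\rho$ in characteristic $0$.

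By Theorem~\ref{thorne}, $\rho|_{G_{F'}}$ is automorphic. By solvable descent \cite[Lemma~2.2.2]{BLGGT}, $\rho$ comes from a Hilbert eigenform $f$ over $F$, of parallel weight $r+1$. The representation $\rho$ is unramified outside $p$ and crystalline above $p$. Local-global compatibility (\cite{Tay} and \cite[Thm.~4.3]{Kis08}) shows that $f$ has level one.

Since $\rho$ is residually absolutely irreducible, it has a model over the field $K$ generated by its traces. This field is a completion of $E_f$ above $p$. By Proposition~\ref{component}(b) the residue field of $KL$ contains $\xi_0$, whose degree is at least $C_0p^j$. Finally, $[KL:K]\le2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
(a) The integer $r$ with expansion $\su_n\,\frac m2$ is $n$-admissible and has $n+4$ digits. Apply Theorem~\ref{depth} and put $k=r+1$.

(b) The congruence on $k$ says that $k-1=pr'+m/2$ with $r'$ even. Cut the expansion of $r'$ into blocks of the length of the word $\sw\,\su_3\,1\,\sw\,\su_3$. By the law of large numbers, there is $\delta_1>0$ such that at least $\delta_1\log_pr'$ blocks equal this word, for all $r'$ outside a set of density $0$.

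In each such block, exactly one of the two copies of $\sw\,\su_3$ is preceded in $r'$ by digits with even sum. From these copies select the $\su_3$ in the last block, and the $\sw$ in every other block. The words $\sw$ and $\su_3$ and the whole expansion of $r'$ have even digit sum, so the gaps between the selected words do too. Thus $k-1$ is $j$-admissible with $j\ge\delta_1\log_pr'$. Theorem~\ref{depth} gives the claim for any $\delta<\delta_1$.
\end{proof}

For $p=17$, the unit root $\zeta$ satisfies $\zeta^2-2\zeta+17=0$, and its order modulo $17^n$ is $8\cdot17^{n-1}$. So $\xi_0$ has degree at least $4\cdot17^{n-1}$. This gives the example of Section~1.

\section{Degrees of coefficient fields: questions}

We have used only one component of the crystalline deformation space, and only digits for which the rational maps can be written down. Compositions of the maps attached to other digits may well have few preimages of small degree too, but we have not proved this.

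\begin{question}
Fix $F$ and an integer $g$. Does the proportion of eigenforms $f\in S_k(F)$ with $[E_f:\QQ]\le g$ tend to $0$ as $k\to\infty$?
\end{question}

Over $\QQ_p$ there is a single Hodge line. The configurations of Section~\ref{geom} then consist of three lines and have no cross ratio. The following consequence of Maeda's conjecture is therefore not reached by our argument.

\begin{question}
Is there $\delta>0$ such that, for infinitely many $k$, some elliptic eigenform of level one and weight $k$ has a coefficient field of degree at least $k^\delta$?
\end{question}

\end{document}
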